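# Upper tails for the second eigenvalue of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_{n,d}$ be a uniformly random simple $d$-regular graph on $n$ vertices. We determine the asymptotics of the logarithmic probability that its second largest, or its smallest, eigenvalue exceeds the typical size $2\sqrt d$ by a constant factor, whenever both $d$ and $n/d$ grow faster than every power of $\log n$. The rate comes from a variational problem in which the cost of planting a graph is offset by the entropy of its embeddings. For fixed $d$, and for random lifts of an arbitrary base graph, we determine the upper-tail probability up to a constant factor at all but a discrete set of levels.

## 1. Introduction

Given integers $n$ and $d\ge3$ with $nd$ even, let $G_{n,d}$ be chosen uniformly among the simple $d$-regular graphs on $[n]$. Denote its adjacency eigenvalues by $d=\lambda_1\ge\dots\ge\lambda_n$, and set $\lambda:=\max\{\lambda_2,-\lambda_n\}$ and $p:=d/n$.

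The typical value of $\lambda$ is well understood. Friedman [Fr] proved that $\lambda=2\sqrt{d-1}+o(1)$ with high probability when $d$ is fixed; see also [Bo, HY]. For growing $d$, the bound $\lambda=O(\sqrt d)$ was established in increasing generality in [FKS, CGJ, TY], and the sharp constant in [BHKY, Sa, He]. This paper asks how likely $\lambda$ is to exceed its typical value by a constant factor.

For growing $d$, the works above give failure probabilities that are polynomially, or slightly superpolynomially, small. To our knowledge, not even the order of magnitude of the logarithmic upper-tail probability was known. The closest result concerns the binomial random graph. There, Augeri and Basak [AB] found a large deviation principle of speed $np$ for the second eigenvalue, driven by a vertex of large degree. A regular graph has no such vertex, and its edges are dependent. Upper tails of subgraph counts in $G_{n,d}$ were studied in [BD, BK].

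Our approach comes from the work of Cohen Antonir, Harel, Mousset, and Samotij [CHMS] on counts of irregular subgraphs in $G_{n,p}$. Earlier work [HMS] showed that the upper-tail event forces the appearance of a small *core*, and that for many regular subgraphs the number of cores is negligible. The authors of [CHMS] treat a regime in which it is not. They trim each core to a *hub-core*, which has a small vertex cover, and show that hub-cores can be counted by counting their vertex sets. The price of a hub-core $F$ is then essentially
$$e_F\log(1/p)-v_F\log(n/v_F).$$

We show that the same mechanism governs eigenvalues. The relevant graphs have $O(d)$ vertices, so the price becomes $(e_F-v_F)\log(1/p)$.

**Definition 1.1 (hub-cores).** A graph $F\subseteq K_n$ without isolated vertices is a *$K$-hub-core* if:

- (H1) it has a vertex cover $S$ with $|S|\le d^{2/3}$ such that every vertex outside $S$ has degree at least two;
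- (H2) there are positive weights $(w_i)_{i\in V(F)}$ with $\sum_iw_i^2\le4$ and $w_iw_j\ge1/(K\sqrt d)$ for every $ij\in F$.

Condition (H1) is modelled on [CHMS]. We add (H2) because our vertex covers are much larger than theirs. The entropy of hub-cores cannot be ignored. For example, $K_{3,d}$ is a hub-core with $3d$ edges and $p^{-(1+o(1))d}$ copies in $K_n$.

**Theorem 1.2.** *Suppose that $\log\min\{d,n/d\}\gg\log\log n$. For every fixed $\theta>1$, writing $z:=\theta+1/\theta$,*
$$-\log\mathbb P\big(\lambda_2\ge z\sqrt d\big)=\Big(\frac{\theta^2}{2}+o(1)\Big)\,d\log\frac nd,$$
$$-\log\mathbb P\big(\lambda_n\le-z\sqrt d\big)=\big(\theta^2+o(1)\big)\,d\log\frac nd.$$
*The first estimate also holds with $\lambda$ in place of $\lambda_2$.*

Every $z>2$ is of this form. The rate does not tend to zero as $z\to2$, and the two ends of the spectrum have different rates.

### 1.1. Bounded degrees and random lifts

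We also consider two models of bounded degree.

- The first is $G_{n,d}$ with $d$ fixed. Here $\rho:=2\sqrt{d-1}$ and the *new* eigenvalues are $\lambda_2,\dots,\lambda_n$. The *admissible* graphs are the connected simple graphs of maximum degree at most $d$.
- The second is the random $n$-lift of a fixed connected multigraph $B$. Each vertex of $B$ is replaced by a fibre of $n$ vertices, and each edge by the matching given by an independent uniform permutation. Here $\rho$ is the spectral radius of the universal cover of $B$. The new eigenvalues are those on vectors that sum to zero on every fibre, and the admissible graphs are the connected subgraphs of lifts of $B$.

For $\sigma\in\{+,-\}$, let $\lambda^\sigma$ be the maximum of $\sigma\nu$ over new eigenvalues $\nu$. Define
$$\psi_\sigma(x):=\min\{e_F-v_F:\ F\text{ is admissible and }\lambda_{\max}(\sigma A_F)>x\},$$
where $A_F$ is the adjacency matrix of $F$.

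**Theorem 1.3.** *In either model, let $x>\rho$ satisfy $\psi_\sigma(x)<\infty$ and let $0<\varepsilon<x-\rho$. There are $c,C>0$ such that, for all large $n$,*
$$c\,n^{-\psi_\sigma(x)}\le\mathbb P(\lambda^\sigma>x)\le C\,n^{-\psi_\sigma(x-\varepsilon)}.$$

Since $\psi_\sigma$ is integer-valued and non-decreasing, the two bounds match except at its jumps.

The role of small dense subgraphs, or tangles, was discovered by Friedman [Fr]. For sums of random permutations (lifts of a one-vertex graph), Chen, Garza-Vargas, Tropp, and van Handel [CGTV] found the exponent at all levels. Those exponents are attained by vertices with many loops, so they do not transfer to simple graphs. For $G_{n,d}$, Huang and Yau [HY] proved a polynomial upper bound near $\rho$. For lifts, Friedman and Kohler [FK] obtained matching bounds near $\rho$ when $B$ is regular and Ramanujan, and left other base graphs open. Theorem 1.3 covers every base graph.

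We do not treat degrees for which $d$ is unbounded but at most polylogarithmic, or for which $n/d$ is at most polylogarithmic.

## 2. Proof overview

### 2.1. Lower bounds

We switch a clique, or a balanced complete bipartite graph, into a typical regular graph. This adds a matrix of rank at most two, up to a small error. It creates an eigenvalue at the location $\theta+1/\theta$ familiar from spiked matrices [BBP].

### 2.2. Upper bounds

Following Kahn and Szemerédi [FKS], we call a pair $ij$ light or heavy according to the size of $x_ix_j$, where $x$ is an extremal eigenvector. Light pairs behave as in a typical graph, except with negligible probability (Section 4). This step rests on a concentration inequality for $G_{n,d}$, proved in the appendix.

The deviation must therefore come from the heavy edges and the edges at a few hubs. We trim these to a hub-core, bound $e_F-v_F$ from below, and take a union bound in the manner of [CHMS] (Section 5).

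### 2.3. Bounded degrees

Here Talagrand's inequality shows that deleting $O(\log n)$ vertices removes all atypical eigenvalues, with overwhelming probability. Any atypical eigenvalue is then caused by a subgraph of bounded size (Section 7). The use of convex distance for eigenvalues goes back to [AKV].

## 3. Preliminaries

### 3.1. Notation and basic facts

Except in Section 7, $d$ is as in Theorem 1.2, $G:=G_{n,d}$, and $\ell:=\log n$. Thus every fixed power of $\ell$ is both $d^{o(1)}$ and $p^{-o(1)}$.

Let $A$ be the adjacency matrix of $G$, let $J$ be the all-ones matrix, and put
$$M:=(A-pJ)/\sqrt d .$$
The eigenvalues of $M$ are $0$ and $\lambda_i/\sqrt d$ for $i\ge2$. For a vector $x$ and a set $W$, the vector $x_W$ agrees with $x$ on $W$ and vanishes elsewhere. We use two known results.

**Theorem 3.1** ([Sa, TVW]). *With high probability, $\|M\|=2+o(1)$. Moreover, the empirical spectral distribution of $M$ converges in probability to the semicircle law.*

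In particular, for fixed $\theta>1$, $z=\theta+1/\theta$ and $\sigma=\pm$, with high probability
$$\tfrac1n\operatorname{tr}\,(z-\sigma M)^{-1}=1/\theta+o(1).\tag{1}$$

### 3.2. Switchings

The estimates in this subsection follow McKay [McK]. Let $F$ be a subgraph of some $d$-regular graph on $[n]$, and write $\mathbb P_F$ and $\mathbb E_F$ for conditioning on $F\subseteq G$. Call the edges of $G\setminus F$ *residual*. Let $r_v:=d-\deg_Fv$ and $D:=\sum_vr_v$. For a pair $uv\notin F$, consider two experiments.

1. Sample $G$ from $\mathbb P_{F+uv}$ and a uniform oriented edge $(a,b)$ of $G\setminus F$. The outcome is *valid* if $b\ne u$, $a\ne v$ and $ub,va\notin G$.
2. Sample $G$ from $\mathbb P_F$ and uniform residual neighbours $b$ of $u$ and $a$ of $v$. The outcome is *valid* if $a\ne b$ and $uv,ab\notin G$.

The map $G\mapsto G':=G-uv-ab+ub+va$ is a bijection from the valid outcomes of the first experiment to those of the second. The probabilities of corresponding outcomes satisfy
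$$\mathbb P_1=\gamma\,\mathbb P_2,\qquad\text{where }\gamma:=\frac{r_ur_v}{D\cdot\mathbb P_F(uv\in G)}.\tag{2}$$
At most $(2d+2)\max_wr_w$ choices of $(a,b)$ are invalid in the first experiment. Hence, whenever the denominator is positive,
$$\mathbb P_F(uv\in G)\le\frac{r_ur_v}{D-(2d+2)\max_wr_w}.\tag{3}$$
Applying (3) edge by edge gives
$$\mathbb P(F\subseteq G)\le(2p)^{e_F}\qquad\text{whenever }e_F\le nd/5.\tag{4}$$

Let $e(I,I')$ be the number of edges of $G$ with one end in $I$ and the other in $I'$.

**Lemma 3.2.** *There is an absolute constant $C$ such that, for every $s\ge1$, with probability at least $1-e^{-s}$, all $I,I'\subseteq[n]$ satisfy*
$$e(I,I')\le C\big(p|I||I'|+(|I|+|I'|)\ell+s\big).\tag{5}$$

*Proof.* Let $k:=\lceil 15p|I||I'|+2(|I|+|I'|)\ell+s\rceil$. If $k>nd/5$, then $e(I,I')\le3k$ always. Otherwise, (4) gives $\mathbb P(e(I,I')\ge k)\le\binom{|I||I'|}{k}(2p)^k\le e^{-k}$. Now sum over nonempty $I$ and $I'$. ∎

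### 3.3. Concentration

The proof of the following inequality is in Appendix A.

**Proposition 3.3.** *Let $\beta\ge1/n$ and $q\ge p$. Let $\mathcal C$ be a family of real functions on pairs such that every $g\in\mathcal C$ satisfies $|g(ij)|\le2\min\{\beta,|y_iy_j|\}$ for some vector $y=y(g)$ with $\|y\|\le1$. Given a bounded family of reals $(\kappa_g)$, define*
$$Z:=\sup_{g\in\mathcal C}\Big(\kappa_g+\sum_{e\in G}g(e)\Big),\qquad Q:=\sup_{g\in\mathcal C}\sum_{e\in G}g(e)^2 .$$
*Then, for an absolute constant $c>0$ and all $t\ge8\sqrt d/\ell$,*
$$\mathbb P(|Z-\mathbb EZ|\ge t)\le4\exp\Big(-c\min\Big\{\frac{t^2}{q\ell},\frac t\beta\Big\}\Big)+\frac{2\,\mathbb P(Q>q)}{q}.$$

## 4. Light pairs

Let $L\ge\ell^{12}$ be a fixed power of $\ell$ and set
$$\beta:=\frac1{L\sqrt d},\qquad\eta^2:=\frac1{L\ell^6}.$$
A vector $y$ is *flat* if $\|y\|\le1$ and $\|y\|_\infty\le\eta$. A pair $ij$ is *heavy* for $y$ if $|y_iy_j|>\beta$, and *light* otherwise. Define
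$$h(y):=\frac2{\sqrt d}\sum_{ij\in G\text{ heavy}}y_iy_j .$$

**Proposition 4.1.** *Fix $\sigma$, $\theta>1$ and $\varepsilon>0$, and let $z:=\theta+1/\theta$. With probability at least $1-e^{-d\ell^2}$, every flat $y$ and every set $W$ with $|W|\le2dL/\ell^6$ satisfy*
$$\sigma y^TMy\le z\|y\|^2-\theta\|y_W\|^2+\sigma h(y)+\varepsilon .$$

We first record two consequences of (5). Let $g_y(ij):=2\sigma y_iy_j$ if $ij$ is light and $g_y(ij):=0$ otherwise.

**Lemma 4.2.** *The following hold uniformly over flat $y$.*

- *(i) If (5) holds with $s=\ell$, then $h(y)=o(1)$.*
- *(ii) If (5) holds with $s=dL/\ell^4$, then $\sum_{e\in G}g_y(e)^2=O(1/(L\ell^2))$.*

*Proof.* For each power of two $\alpha\in[1/n,2\eta]$, let $I_\alpha:=\{i:\alpha/2<|y_i|\le\alpha\}$. There are $O(\ell)$ such sets, and $|I_\alpha|\le4/\alpha^2$. Edges with an endpoint outside all of them are light and contribute $O(p)$ to the sum in (ii). For $\alpha\ge\alpha'$, inequality (5) gives
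$$e(I_\alpha,I_{\alpha'})=O\big(p/(\alpha\alpha')^2+\ell/\alpha'^2+s\big).$$

For (i), only the case $\alpha\alpha'>\beta$ matters, and then $\alpha/\alpha'\le4\eta^2/\beta$. Multiplying by $\alpha\alpha'$ and summing, we get
$$\sqrt d\,|h(y)|=O\big(\ell^2(p/\beta+\ell\eta^2/\beta+\ell)\big)=o(\sqrt d).$$
For (ii), multiply instead by $4\min\{\alpha\alpha',\beta\}^2$. The total is $O(\ell^2(p+\ell\eta^2+s\beta^2))=O(1/(L\ell^2))$. ∎

*Proof of Proposition 4.1.* Let $\Phi(y):=d^{-1/2}\sum_{i<j}(A_{ij}-p)g_y(ij)$. The sum of $|y_iy_j|$ over all heavy pairs is at most $1/\beta$, and $pL=o(1)$. Therefore
$$\sigma y^TMy=\Phi(y)+\sigma h(y)+o(1).\tag{6}$$

Let $\mathcal U$ be the set of vectors of norm at most $2\theta$ with entries in $n^{-1}\mathbb Z$, at most $2dL/\ell^6$ of which are nonzero. Then $|\mathcal U|=\exp(O(dL/\ell^5))$. For $u\in\mathcal U$, define
$$Z_u:=\sup_{y\text{ flat}}\big(\Phi(y)+2\langle u,y\rangle-z\|y\|^2\big).$$
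Apply Proposition 3.3 to $\sqrt d\,Z_u$, with $t=\varepsilon\sqrt d/4$ and $q$ a large constant multiple of $1/(L\ell^2)$. By Lemmas 3.2 and 4.2(ii),
$$\mathbb P(|Z_u-\mathbb EZ_u|\ge\varepsilon/4)\le\exp\big(-dL/(2\ell^4)\big).\tag{7}$$

To bound $\mathbb EZ_u$, let $\mathcal E$ be the event that $\|M\|\le(2+z)/2$, that (1) holds, and that (5) holds with $s=\ell$. This event has probability $1-o(1)$ and is invariant under relabelling vertices. Put $R:=(z-\sigma M)^{-1}$. On $\mathcal E$, identity (6) and Lemma 4.2(i) give
$$Z_u\le\sup_{y\in\mathbb R^n}\big(2\langle u,y\rangle-y^T(z-\sigma M)y\big)+o(1)=u^TRu+o(1).$$

By symmetry, $\mathbb E[R\mid\mathcal E]$ is a linear combination of $I$ and $J$. Its eigenvalue on constant vectors is $1/z<1/\theta$, and by (1) its other eigenvalue is $1/\theta+o(1)$. Hence $\mathbb E[Z_u\mid\mathcal E]\le\|u\|^2/\theta+o(1)$. Since $|Z_u|=O(\sqrt d)$ always, (7) implies that $\mathbb EZ_u\le\|u\|^2/\theta+\varepsilon/4+o(1)$.

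A union bound in (7) now shows that, with probability at least $1-e^{-d\ell^2}$,
$$Z_u\le\|u\|^2/\theta+\varepsilon/2+o(1)\qquad\text{for all }u\in\mathcal U.$$
Given $y$ and $W$, choose $u\in\mathcal U$ with $\|u-\theta y_W\|\le n^{-1/2}$. Then $\Phi(y)\le z\|y\|^2-\theta\|y_W\|^2+\varepsilon/2+o(1)$, and (6) completes the proof. ∎

## 5. Upper bounds

Let $\mu_\sigma:=\lambda_{\max}(\sigma M)$, $c_+:=1/2$ and $c_-:=1$. This section has two main results. The first says that an atypical eigenvalue forces a hub-core with many more edges than vertices.

**Proposition 5.1.** *Fix $\sigma$, $1<\theta<\theta'$ and $\Lambda\ge1$. There is $K=\ell^{O(1)}$ such that the following holds with probability $1-O(e^{-d\ell^2})$. If $\mu_\sigma\ge\theta'+1/\theta'$ and $\|M\|\le\Lambda\mu_\sigma$, then $G$ contains a $K$-hub-core $F$ with*
$$e_F-v_F\ge c_\sigma\theta^2d-d^{2/3}.$$

The second says that, to first order, only the vertices of a hub-core carry entropy.

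**Proposition 5.2.** *For fixed $\tau>0$ and $K=\ell^{O(1)}$, the probability that $G$ contains a $K$-hub-core $F$ with $e_F-v_F\ge\tau d$ is at most $p^{(\tau-o(1))d}$.*

*Proof of Proposition 5.1.* Let $z:=\theta+1/\theta$, $z':=\theta'+1/\theta'$ and $\varepsilon:=(z'-z)/4$. Fix an integer $k\ge z'(2+\Lambda)/\varepsilon$. Assume that the conclusion of Proposition 4.1 holds for each of $L=\ell^{12},\ell^{24},\dots,\ell^{12k}$, and let $K:=\ell^{24k}$.

*Step 1: separating the hubs.* Let $\xi$ be a unit eigenvector of $\sigma M$ with eigenvalue $\mu_\sigma$. The intervals $(1/(L\ell^6),\ell^6/L)$ are disjoint for the $k$ values of $L$. So for one of these values, the set $I$ of all $i$ with $\xi_i^2$ in the interval satisfies $\|\xi_I\|^2\le1/k$. Fix this $L$ and let $x:=\xi-\xi_I$. Then
$$\sigma x^TMx=\mu_\sigma(1-2\|\xi_I\|^2)+\sigma\xi_I^TM\xi_I\ge\mu_\sigma\Big(1-\frac{2+\Lambda}k\Big)\ge z+3\varepsilon .$$
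Let $T:=\{i:x_i^2\ge\ell^6/L\}$. Then $|T|\le L/\ell^6$, and $y:=x-x_T$ is flat.

Let $C$ consist of all edges of $G$ that meet $T$ or are heavy for $y$, and let $W:=V(C)\setminus T$. Each endpoint $j$ of a heavy pair has $|y_j|>\beta/\eta$. Hence
$$|W|\le d|T|+\eta^2/\beta^2\le2dL/\ell^6 .$$
The matrix $pJ/\sqrt d$ contributes $O(\sqrt{p|T|})=o(1)$ to $x^TMx-y^TMy$. Applying Proposition 4.1 to $y$ and $W$, and using $\|x_T\|^2+\|y\|^2\le1$, we obtain
$$\frac2{\sqrt d}\sum_{ij\in C}\sigma x_ix_j\ge z\|x_T\|^2+\theta\|x_W\|^2+\varepsilon .\tag{8}$$

Delete from $C$ all edges with $\sigma x_ix_j\le0$; this preserves (8). If $\sigma=-$, then $C$ is now bipartite. Replace $x$ by its entrywise absolute value, so that $\sigma$ disappears from (8).

*Step 2: trimming.* The set $S:=T\cup\{i\in W:x_i^2>\beta\}$ is a vertex cover of $C$, and $|S|\le L+1/\beta\le d^{2/3}$. For $v\in W\setminus S$, let $N(v)\subseteq S$ be its neighbourhood in $C$ and let $t_v:=|N(v)|$. Let $F$ be obtained from $C$ by deleting all $v\notin S$ with $t_v\le1$ and then all isolated vertices.

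Then $F$ satisfies (H1). It also satisfies (H2), with $w_i:=x_i+\beta$. Indeed, $v_F\le1/\beta^2$, and every edge has $w_iw_j\ge\beta/\sqrt L$. Define
$$\kappa_0:=e(C[S]),\qquad\kappa_1:=\sum_{v\notin S,\ t_v\ge1}(t_v-1),\qquad\kappa:=\kappa_0+\kappa_1 .$$
Then $e_F-v_F\ge\kappa-|S|$ and $e_F\le2\kappa$. It remains to prove that $\kappa\ge c_\sigma\theta^2d$. We may assume that $\kappa\le\theta^2d$.

*Step 3: eliminating the vertices outside the cover.* Suppose first that $v\notin S$ has a single neighbour $i$, and that $i\notin T$. Then $iv$ is heavy, so $x_ix_v\le x_v^2\eta^2/\beta$. Together, such vertices contribute at most $2\eta^2/(\beta\sqrt d)=o(1)$ to the left-hand side of (8).

For every other $v\notin S$ with $t_v\ge1$, completing the square and applying the Cauchy–Schwarz inequality gives
$$\frac{2x_v}{\sqrt d}\sum_{i\in N(v)}x_i-\theta x_v^2\le\frac1{\theta d}\Big(\sum_{i\in N(v)}x_i\Big)^2\le\frac{\|x_{N(v)}\|^2+(t_v-1)\|x_{N(v)}\|^2}{\theta d}.$$
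Since $G$ is $d$-regular, the sum of $\|x_{N(v)}\|^2$ over these $v$ is at most $d\|x_T\|^2+\eta^2e_F=d\|x_T\|^2+o(d)$. As $z-1/\theta=\theta$, inequality (8) yields
$$\frac2{\sqrt d}\sum_{ij\in C[S]}x_ix_j+\frac1{\theta d}\sum_{v\notin S,\ t_v\ge1}(t_v-1)\|x_{N(v)}\|^2>\theta\|x_S\|^2 .\tag{9}$$

*Step 4: solving the variational problem.* Let $a:=\sqrt{2\kappa_0/d}$. By the Cauchy–Schwarz inequality, the first term of (9) is at most $a\|x_S\|^2$. Thus $a+\kappa_1/(\theta d)>\theta$, and
$$\kappa/d>a^2/2+\theta^2-\theta a\ge\theta^2/2 .$$
This settles the case $\sigma=+$.

If $\sigma=-$, split $S$ into $S'$ and $S''$ according to the bipartition of $C$. Each $N(v)$ lies in one of these sets; split $\kappa_1=\kappa'+\kappa''$ accordingly. Put $U:=\theta^2d$. Multiplying (9) by $\theta d$ gives
$$2\sqrt{\kappa_0U}\,\|x_{S'}\|\|x_{S''}\|>(U-\kappa')\|x_{S'}\|^2+(U-\kappa'')\|x_{S''}\|^2 .$$
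However, $\kappa\le U$ implies that $(U-\kappa')(U-\kappa'')\ge U(U-\kappa_1)\ge U\kappa_0$. The last display then contradicts the AM–GM inequality, so $\kappa>\theta^2d$. ∎

*Proof of Proposition 5.2.* We count the $K$-hub-cores with $v$ vertices and $m$ edges, where $m-v\ge\tau d$. By (H1), $v\le m/2+d^{2/3}$, so $m\le3(m-v)$.

There are $\binom nv\le p^{-v}e^{O(d)}$ choices for the vertex set. The weights in (H2) lie in $[1/(2K\sqrt d),2]$. After rounding them up to powers of two, there are $O(\ell)^v$ choices for the weights, and their squares sum to at most $16$. At most $256K^2d$ pairs then have weight product at least $1/(K\sqrt d)$, and all edges are among these pairs.

Hence $m\le256K^2d\le nd/5$. Since $m\ge\tau d$, there are $\ell^{O(m)}$ choices for the edges. By (4), the expected number of these hub-cores in $G$ is at most
$$p^{-v}\,\ell^{O(m)}\,(2p)^m=p^{(1-o(1))(m-v)},$$
where we used $\log(1/p)\gg\log\ell$. Summing over the at most $n^3$ pairs $(v,m)$ completes the proof. ∎

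*Proof of the upper bounds on the probabilities in Theorem 1.2.* Combine Propositions 5.1 and 5.2, with the smaller of the two parameters in Proposition 5.1 arbitrarily close to the larger. For all fixed $\theta>1$ and $\Lambda\ge1$, we get
$$\mathbb P\big(\mu_\sigma\ge\theta+1/\theta\text{ and }\|M\|\le\Lambda\mu_\sigma\big)\le p^{(c_\sigma\theta^2-o(1))d}.\tag{10}$$
Taking $\Lambda=1$ and both signs gives $\mathbb P(\|M\|\ge z)\le p^{(\theta^2/2-o(1))d}$. This is the claimed bound for $\lambda$, and hence for $\lambda_2$.

For $\lambda_n$, let $z_1:=2\theta+1/(2\theta)$. We have just shown that $\mathbb P(\|M\|\ge z_1)\le p^{(2\theta^2-o(1))d}$. On the complementary event, apply (10) with $\sigma=-$ and $\Lambda=z_1/z$. ∎

## 6. Lower bounds

The lower bounds on the probabilities in Theorem 1.2 follow from the next proposition by letting $\theta'\to\theta$.

**Proposition 6.1.** *For fixed $\sigma$ and $1<\theta<\theta'$, we have $\mathbb P(\mu_\sigma>\theta+1/\theta)\ge p^{(c_\sigma\theta'^2+o(1))d}$.*

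*Proof.* Let $z:=\theta+1/\theta$ and $t:=\lceil\theta'\sqrt d\rceil$. Fix a copy $F\subseteq K_n$ of $K_t$ if $\sigma=+$, and of $K_{t,t}$ if $\sigma=-$. Then $e_F=(c_\sigma\theta'^2+o(1))d$.

If $\sigma=+$, let $u$ be the unit vector constant on $V(F)$, and let $u':=0$. If $\sigma=-$, let $u$ be the unit vector equal to $\pm(2t)^{-1/2}$ on the two sides of $F$, and let $u'$ be the unit vector constant on $V(F)$. In both cases, up to an error of norm $o(1)$,
$$\sigma A_F/\sqrt d=\theta'(uu^T-u'u'^T).$$

Let $G_0\sim G_{n,d}$, with matrix $M_0$ and resolvent $R:=(z-\sigma M_0)^{-1}$. We claim that, with high probability,
$$\|M_0\|=2+o(1),\qquad e(G_0\cap F)=o(d),\qquad u^TRu=1/\theta+o(1),\qquad u'^TRu=o(1).\tag{11}$$
The first statement is Theorem 3.1, and the second follows from Markov's inequality.

For the last two, fix a graph satisfying the first statement and (1), and relabel its vertices at random. The squares of the off-diagonal entries of $R$ indexed by $V(F)$ have expected sum $O(t^2/n)=o(1)$. The average of the diagonal entries over a given $t$-set has mean $1/\theta+o(1)$ and variance $O(1/t)$. This proves the claim.

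Given $G_0$ satisfying (11), we insert the missing edges of $F$ one at a time, in a fixed order. To insert $ij$, choose distinct vertices $a,b\notin V(F)$ such that:

- $ib$ and $ja$ are edges of $G_0$ that have not yet been removed;
- $ab$ is not an edge of the current graph;
- each of $a$ and $b$ has been chosen fewer than $d^{1/4}$ times before.

Then replace $ib,ja$ by $ij,ab$. Only $o(d)$ neighbours of $i$ or $j$ are excluded individually. The number of edges of $G_0$ between the two neighbourhoods is at most $pd^2+\|M_0\|d^{3/2}=o(d^2)$, and only $O(d)$ edges have been added. So there are at least $d^2/2$ choices at each step.

Each step can be reversed in at most $nd$ ways, and there are at most $2^{e_F}$ possibilities for $G_0\cap F$. The resulting graphs therefore make up a proportion at least $\frac12(p/4)^{e_F}$ of all $d$-regular graphs.

The removed edges form a bipartite graph with degrees at most $t$ on one side and $O(d^{1/4})$ on the other. The added edges $ab$ form a graph of maximum degree $O(d^{1/4})$. These two graphs, and also $G_0\cap F$, have adjacency matrices of norm $o(\sqrt d)$. Thus every resulting graph satisfies $\sigma M=\sigma M_0+\theta'(uu^T-u'u'^T)$, up to an error of norm $o(1)$. For $y:=Ru$, it follows from (11) that
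$$y^T(\sigma M-z)y=-\frac1\theta+\frac{\theta'}{\theta^2}+o(1)>0 .$$
Hence $\mu_\sigma>z$. ∎

## 7. Bounded degrees

In this section, $G$ is drawn from either model of Section 1.1, $A$ is its adjacency matrix, and $\Delta$ is its maximum degree. Let $\Pi$ be the orthogonal projection onto the constant vectors or, for lifts, onto the vectors constant on each fibre. The matrix $A\Pi$ does not depend on the outcome and has entries $O(1/n)$. The eigenvalues of $N:=A-A\Pi$ are zero and the new eigenvalues.

We use three known facts.

- **(F1)** $\|N\|\le\rho+o(1)$ with high probability [Fr, BC].
- **(F2)** Any prescribed set of $m\le\sqrt n$ edges appears with probability at most $(C/n)^m$. A prescribed copy of a fixed admissible graph $F$, consistent with the fibres, appears with probability $\Theta(n^{-e_F})$. See [McK] for $G_{n,d}$; for lifts this is immediate.
- **(F3)** Let $\omega$ be a tuple of independent uniform permutations and let $\mathcal A$ be a nonempty set of tuples. With probability at least $1-e^{-t^2/16}/\mathbb P(\mathcal A)$, there is a distribution $\nu$ on $\mathcal A$, depending on $\omega$, such that $\sum_i\mathbb P_{\omega'\sim\nu}(\omega'_i\ne\omega_i)^2\le t^2$. Here $i$ ranges over all entries of all the permutations [Ta, McD].

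**Lemma 7.1.** *For all $\varepsilon,k>0$, with probability $1-O(n^{-k})$, there is a set $S$ of $O(\log n)$ vertices such that deleting the corresponding rows and columns of $N$ leaves a matrix of norm at most $\rho+2\varepsilon$.*

*Proof.* A lift is a function of independent uniform permutations. For $G_{n,d}$ we use the configuration model, in which consecutive entries of a uniform permutation of the half-edges are paired. The result is simple with probability bounded away from zero, so it suffices to work in this model.

Let $\mathcal A$ be the event that $\|N\|\le\rho+\varepsilon$. By (F1), $\mathbb P(\mathcal A)=\Omega(1)$. Apply (F3) with $t^2=16k\log n$, and let $\bar N$ be the $\nu$-average of the matrices $N(\omega')$. Then $\|\bar N\|\le\rho+\varepsilon$.

For an edge $e$ of $G$, let $q_e$ be the $\nu$-probability that one of the at most two entries defining $e$ is changed. Then $\sum_eq_e^2\le2t^2$. Let $S$ consist of the endpoints of all edges with $q_e>\varepsilon/(2\Delta)$, so that $|S|=O(\log n)$. Degrees do not depend on the outcome, so each vertex gains as many edges as it loses. Every row of $N-\bar N$ indexed outside $S$ therefore has absolute sum at most $\varepsilon$, and the lemma follows. ∎

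**Lemma 7.2.** *For all $\Delta$ and $\varepsilon>0$, there are $r$ and $\delta>0$ with the following property. Let $\Gamma$ be a multigraph of maximum degree at most $\Delta$, let $S\subseteq V(\Gamma)$, and let $P$ be a symmetric matrix. Put $H:=\sigma A_\Gamma-P$ and $\mu:=\lambda_{\max}(H)$. Suppose that*

- *$y^THy\le(\mu-\varepsilon)\|y\|^2$ for all $y$ vanishing on $S$, and*
- *$\|Py\|\le\delta\|y\|$ for all $y$ supported within distance $r$ of $S$.*

*Then some set $U$ of vertices within distance $r$ of $S$ satisfies $\lambda_{\max}(\sigma A_{\Gamma[U]})\ge\mu-\varepsilon$.*

*Proof.* Let $\delta:=\varepsilon/8$ and let $r\ge16\Delta/\varepsilon$ be even. Let $\xi$ be a unit eigenvector for $\mu$. For some even $j<r$, the squared norm of $\xi$ on the vertices at distance $j$ or $j+1$ from $S$ is at most $2/r$. Let $U$ be the set of vertices at distance at most $j$ from $S$, and let $\xi_1:=\xi_U$ and $\xi_2:=\xi-\xi_1$.

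Then $\zeta:=\xi_1^TH\xi_2$ satisfies $|\zeta|\le2\Delta/r+\delta\le\varepsilon/4$, and $\xi_i^TH\xi_i=\mu\|\xi_i\|^2-\zeta$ for $i=1,2$. The case $i=2$ gives $\|\xi_2\|^2\le1/4$. The case $i=1$ then gives $\sigma\xi_1^TA_\Gamma\xi_1\ge(\mu-\varepsilon/3-\delta)\|\xi_1\|^2$. ∎

*Proof of Theorem 1.3.* Every admissible tree embeds in the universal cover, and so has spectral radius at most $\rho$. In particular, $\psi_\sigma(x)\ge0$.

For the lower bound, let $F$ attain $\psi_\sigma(x)$. Since $F$ is connected and is not a tree, every $F'\subseteq F$ has $e_{F'}-v_{F'}\le e_F-v_F$. By (F2), the first two moments of the number of copies of $F$ are both $\Theta(n^{v_F-e_F})$. The expected number of copies that are not induced is $O(n^{v_F-e_F-1})$. So $G$ contains an induced copy of $F$ with probability $\Omega(n^{-\psi_\sigma(x)})$.

On this event, take a top eigenvector of $\sigma A_F$, extend it by zero, and apply $I-\Pi$. This changes the Rayleigh quotient by $O(1/n)$, so $\lambda^\sigma>x$.

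For the upper bound, it suffices to prove that $\mathbb P(\lambda^\sigma>x)=O(n^{-\psi_\sigma(x-2\varepsilon)})$ whenever $x>\rho+3\varepsilon$. Let $k:=\psi_\sigma(x)+1$. Suppose that $\lambda^\sigma>x$ and that the conclusion of Lemma 7.1 holds.

Apply Lemma 7.2 to $G$ with $P=\sigma A\Pi$. Its second hypothesis holds because only $O(\log n)$ vertices lie within distance $r$ of $S$. Passing to a component, we obtain a connected induced subgraph $\Gamma$ with $O(\log n)$ vertices and $\lambda_{\max}(\sigma A_\Gamma)>x-\varepsilon$.

A connected graph with $v$ vertices and $v+j$ edges is a spanning tree plus $j+1$ edges. By (F2), for fixed $j$ and $v=O(\log n)$, the expected number of such subgraphs of $G$ is at most $n^{-j}C^vv^{2j+2}$, for a constant $C$. If $j$ is a large enough constant, these bounds sum to $O(n^{-k})$. We may therefore assume that $e_\Gamma-v_\Gamma<j$.

Let $S'$ be the set of endpoints of the at most $j$ edges of $\Gamma$ outside a spanning tree. Then $\Gamma-S'$ is a forest, so its spectral radius is at most $\rho$. Apply Lemma 7.2 again, to $\Gamma$ and $S'$ with $P=0$. We obtain an admissible subgraph $F$ of bounded size with $\lambda_{\max}(\sigma A_F)>x-2\varepsilon$.

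There are only finitely many possibilities for $F$. By (F2), each appears with probability $O(n^{v_F-e_F})=O(n^{-\psi_\sigma(x-2\varepsilon)})$. ∎

## Appendix A. Proof of Proposition 3.3

We expose the edges of $G$ in a random order, as in [DFRS], and estimate the resulting martingale by switchings.

By approximation, we may assume that $\mathcal C$ is finite. Let $g_G$ attain the supremum defining $Z(G)$. Every $g\in\mathcal C$ satisfies $\sum_eg(e)^2\le2$, where the sum is over all pairs. It also satisfies $\sum_{e\in\Gamma}|g(e)|\le\Delta(\Gamma)$ for every graph $\Gamma$.

Define the *influence*
$$f_F(e):=\mathbb E_{F+e}Z-\mathbb E_FZ,$$
which we take to be zero if $e\in F$ or if no $d$-regular graph contains $F+e$. We always have $|f_F(e)|\le2d$. Call $F$ *$r$-balanced* if $r/2\le r_v\le2r$ for every vertex $v$.

**Lemma A.1.** *If $r\ge\ell^2$ and $F$ is $r$-balanced, then*
$$\max_e|f_F(e)|=O(\beta)\qquad\text{and}\qquad\sum_e\mathbb P_F(e\in G)f_F(e)^2=O(\mathbb E_FQ+p).$$

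*Proof.* We only condition on graphs $F'\supseteq F$ with at most $5\ell$ additional edges. Their residual degrees lie in $[r/3,2r]$. Hence $D=\Theta(nr)$ and, by (3), $\mathbb P_{F'}(e\in G)=O(r/n)$ for all $e\notin F'$. All implicit constants below are absolute.

*Step 1: an identity.* Run the two experiments of Section 3.2 for $F'$ and $uv$. The first is invalid with probability $O(p)$, and we claim that so is the second. Indeed, the events $uv\in G$ and $a=b$ have probabilities $O(r/n)$ and $O(1/n)$. Outside these events, $ab\in G$ has probability
$$O\big(r^{-2}\big(nd\,(r/n)^2+n^2(r/n)^3\big)\big)=O(p),$$
where the two terms correspond to $ab\in F'$ and $ab\notin F'$. It follows from (2) that $\gamma=1+O(p)$.

Let $\tilde Z:=Z-\mathbb E_{F'}Z$. Using (2) and the fact that $\mathbb E_2\tilde Z=0$, we obtain
$$f_{F'}(uv)=\mathbb E_1[Z(G)-Z(G');\text{valid}]+\mathbb E_1[\tilde Z;\text{invalid}]-\gamma\,\mathbb E_2[\tilde Z;\text{invalid}].\tag{12}$$

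List the four pairs as $(uv,ab,ub,va)$ in the first experiment and as $(ub,va,uv,ab)$ in the second. In either case, the first two are residual edges of $G$. By inclusion–exclusion, the indicator of invalidity is a signed sum of the indicators of four events $\mathcal B$. Each has probability $O(p)$, and consists of a condition on $(a,b)$ and the requirement that some of the last two pairs be edges.

Let $e_1,\dots,e_m$ be the first two pairs followed by the other pairs that $\mathcal B$ requires. Given $(a,b)$ and $\mathcal B$, the graph $G$ has law $\mathbb P_{F'+e_1+\dots+e_m}$. Telescoping gives
$$\mathbb E[\tilde Z;\mathcal B]=\sum_{i=1}^m\mathbb E\big[f_{F'+e_1+\dots+e_{i-1}}(e_i);\mathcal B\big].\tag{13}$$

*Step 2: the maximum.* Let $m_k$ be the largest absolute influence over all $F'$ with at most $k$ additional edges. Since $|Z(G)-Z(G')|\le8\beta$, identities (12) and (13) give $m_k\le8\beta+O(p)\,m_{k+3}$. Iterating $\lfloor\ell\rfloor$ times and then using $m_k\le2d$ shows that $m_0=O(\beta)$.

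*Step 3: the mean square.* A *$k$-scheme* is a nonnegative function $\omega(X,e)$, where $X$ is a set of at most $k$ pairs outside $F$ and $e\notin F\cup X$ is a pair, such that
$$\sum_{X\subseteq G}\omega(X,e)\le1\quad\text{for every pair }e\text{ and every }d\text{-regular }G\supseteq F.\tag{14}$$
Let $E_k$ be the supremum, over all $k$-schemes, of
$$\sum_{X,e}\omega(X,e)\,\mathbb P_F(X+e\subseteq G)\,f_{F\cup X}(e)^2 .$$
The sum in the lemma is $E_0$, and $E_k\le2n^2d^2$ for all $k$. By the same iteration as in Step 2, it suffices to prove that
$$E_k=O(\mathbb E_FQ+p)+O(p)\,E_{k+3}.\tag{15}$$

Fix a $k$-scheme and an orientation of each pair. Apply (12) and (13) with $F'=F\cup X$, square, and use the Cauchy–Schwarz inequality. Then multiply by $\omega(X,uv)\,\mathbb P_F(X+uv\subseteq G)$. By (2), in either experiment, an outcome $(G,a,b)$ with $X\subseteq G$ receives weight
$$O\big(\omega(X,uv)\,\mathbb P_F(G)/(nr)\big).\tag{16}$$

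Consider first the main term of (12). We have
$$(Z(G)-Z(G'))^2\le4\sum g_G(e)^2+4\sum g_{G'}(e)^2,$$
where both sums run over the four pairs. We transfer the second sum to the second experiment using (2). By (14) and (16), each quadruple $(u,v,a,b)$ whose first two pairs are residual has total weight $O(\mathbb P_F(G)/(nr))$.

A given residual edge occurs among the first two pairs of $O(nr)$ quadruples. A given pair occurs among the last two pairs of $O(r^2)$ quadruples. The main term therefore contributes $O(\mathbb E_FQ+r/n)=O(\mathbb E_FQ+p)$.

Now consider a term of (13). The Cauchy–Schwarz inequality supplies a factor $\mathbb P(\mathcal B)=O(p)$. It remains to show that the weighted sum of $f_{F\cup X+e_1+\dots+e_{i-1}}(e_i)^2$ is $O(E_{k+3})$. We drop the requirement that any of the last two pairs after $e_i$ be an edge. We then check that the weights form a constant multiple of a $(k+3)$-scheme, with set $(X+e_1+\dots+e_{i-1})\setminus F$ and pair $e_i$.

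- Suppose that $i\ge2$. Given $G$ and $e_i$, there are $O(nr)$ quadruples if $i=2$ and $O(r^2)$ quadruples if $i\ge3$. So (14) for the new weights follows from (16) and from (14) for $\omega$.
- Suppose that $i=1$ in the first experiment. Summing (16) over the $O(nr)$ choices of $(a,b)$ gives $O(\omega(X,uv))$.
- Suppose that $i=1$ in the second experiment. Summing over the $O(r)$ choices of $a$, and then over $v$, gives the pair $ub$ the weight $O(n^{-1}\sum_v\omega(X,uv))$. This again satisfies (14) up to a constant.

This proves (15), and the lemma. ∎

*Proof of Proposition 3.3.* Order the edges of $G$ uniformly at random. Let $F_k$ consist of the first $k$ edges and let $Z_k:=\mathbb E_{F_k}Z$. Put $r(k):=d-2k/n$, and let $k^*$ be the first $k$ with $r(k)\le\sqrt d/\ell$.

Stop the martingale $(Z_k)$ at time $k^*$, or earlier if $F_k$ is not $r(k)$-balanced or if $\mathbb P_{F_k}(Q>q)>q$. For every fixed $G$, the Chernoff bound for the hypergeometric distribution shows that balance is maintained up to time $k^*$ with probability at least $1/2$. By Doob's maximal inequality, the second stopping condition is ever met with probability at most $\mathbb P(Q>q)/q$.

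Before stopping, $\mathbb E_{F_k}Q\le3q$, since $Q\le2$. The next edge equals $e$ with probability $2\,\mathbb P_{F_k}(e\in G)/(n\,r(k))$, and the increment is then $f_{F_k}(e)$. By Lemma A.1, the increments are $O(\beta)$ and the predictable quadratic variation is at most
$$\sum_{k<k^*}O\Big(\frac{q}{n\,r(k)}\Big)=O(q\ell).$$
By Freedman's inequality [Fre], the stopped martingale deviates from $\mathbb EZ$ by at least $t/2$ with probability at most $2\exp(-c\min\{t^2/(q\ell),t/\beta\})$.

Finally, if $F_{k^*}$ is balanced, then $G\setminus F_{k^*}$ has maximum degree at most $2\sqrt d/\ell$ for every completion $G$. Hence $|Z-Z_{k^*}|\le4\sqrt d/\ell\le t/2$. The probability that $|Z-\mathbb EZ|\ge t$ is at most twice the probability that this happens and balance is maintained. The proposition follows. ∎
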